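\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\sep}{sep}

\title{Iterated-logarithm bounds for guillotine-separable subfamilies\\ of axis-parallel rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sheet carrying $n$ disjoint axis-parallel rectangles is cut in two along a straight line, the pieces are cut again in the same way, and so on. Pach and Tardos (2000) proved that $\Omega(n/\log n)$ of the rectangles can always be brought intact onto different pieces, and asked whether a constant fraction of them can. We show that the answer is no, and that the correct order is $n/\log^* n$, where $\log^*$ is the iterated logarithm. Horizontal and vertical cuts always suffice to save $(1/12-o(1))\,n/\log^* n$ rectangles. For some families, even cuts in arbitrary directions save at most $(2+o(1))\,n/\log^* n$.

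The upper bound adapts an argument of Borga, Da Silva and Gwynne for the Brownian separable permutons: we view a cutting sequence as a discarding rule on a fragmentation and follow a tagged point. The lower bound comes from a reduction from $n$ rectangles to polylogarithmically many, at an additive cost.
\end{abstract}

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\foreach \i in {1,...,10}{
 \draw[fill=gray!25] ({0.35*\i},{0.35*(\i-1)}) rectangle ({7+0.35*\i},{0.35*\i});}
\draw[fill=red!35] (1.75,1.75) rectangle (2.1,3.5);
\draw[fill=blue!35] (8.75,0) rectangle (9.1,1.75);
\node[left] at (1.7,2.7) {\small left slot};
\node[right] at (9.15,0.8) {\small right slot};
\node at (5.2,1.57) {\scriptsize $W_u$};
\node at (5.2,1.92) {\scriptsize $W_{u+1}$};
\end{tikzpicture}
\caption{\label{fig:stair}One generation of the construction, not to scale. Many pairs of slots are placed along a staircase of planks, and each slot holds a smaller staircase with its own slots. Keeping planks near $W_u$ typically costs half of what the two slots at $u$ could provide.}
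\end{figure}

\tableofcontents

\section{Introduction}

A guillotine cut divides a convex piece of the plane into two along a straight line. How many objects of a given family can be isolated by such cuts is a basic question of combinatorial geometry. It also matters for algorithms, because families which can be isolated in this way can be optimized over by dynamic programming.

This paper determines the answer for axis-parallel rectangles, up to a constant factor. Section~\ref{sec:results} introduces the problem, reviews earlier work and states the results. Section~\ref{sec:open} lists some remaining questions, and Section~\ref{sec:tech} describes the proofs and the origin of their ingredients.

\subsection{Guillotine cutting results}\label{sec:results}

\subsubsection{Cutting sequences and separable families}

A \textbf{box} is a product of two non-empty bounded open intervals. A \textbf{packing} is a finite family of pairwise disjoint boxes.

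A \textbf{cutting sequence} starts with a single \textbf{cell}, the whole plane, and has finitely many steps. Each step chooses a current cell $Q$ and a line $\ell$ meeting it, and replaces $Q$ by the two components of $Q\setminus\ell$. We call $Q\cap \ell$ a \textbf{cut}, and we say that it \textbf{crosses} the boxes that it intersects. The sequence is \textbf{axis-parallel} if all its cuts are horizontal or vertical.

A family $\cS$ of boxes is \textbf{separable} if there is a cutting sequence such that each member of $\cS$ is contained in a final cell, and no two members are in the same final cell. We write $\sep(\cF)$ for the largest size of a separable subfamily of $\cF$, and $\sep_\perp(\cF)$ for the same quantity when only axis-parallel sequences are allowed. Boxes outside the chosen subfamily may be crossed freely. We study
\[
g(n):=\min_{\cF}\sep(\cF)\qquad\text{and}\qquad g_\perp(n):=\min_{\cF}\sep_\perp(\cF),
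\]
where both minima are over packings of $n$ boxes. Clearly $g_\perp(n)\le g(n)$. Working with disjoint compact rectangles instead makes no difference, see Remark~\ref{rem:compact}.

\subsubsection{The size of the largest separable subfamily}

Urrutia asked whether a constant fraction of any family of disjoint convex sets in the plane can be separated. Pach and Tardos \cite{PT} showed that this fails already for line segments, where one may be unable to save more than $O(n^{\log 2/\log 3})$ out of $n$. For axis-parallel rectangles they proved the lower bound $\Omega(n/\log n)$, and raised the question of whether the truth is linear. The assertion that it is linear is known as the \emph{Pach--Tardos conjecture}. It has been considered both for $g$ and for $g_\perp$. Later work includes the following.
\begin{itemize}
\item Abed, Chalermsook, Correa, Karrenbauer, P\'erez-Lantero, Soto and Wiese \cite{Abed} proved a linear bound for squares, also with weights. They gave packings in which axis-parallel cuts save only about $n/2$ members.
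\item The same authors showed that a linear bound for $g_\perp$ would give a constant-factor approximation for the \emph{maximum independent set of rectangles}, through a dynamic program which computes $\sep_\perp$ in polynomial time.
\item Khan and Pittu \cite{KP} improved the constants for squares and obtained linear bounds for further classes of rectangles.
\item Mitchell \cite{Mitchell} found a constant-factor approximation for the independent set problem, and G\'alvez et al.\ \cite{Galvez} improved the factor. These algorithms use cuts with bends and so do not decide the conjecture.
\end{itemize}
For general packings, we know of no earlier improvement on the order $n/\log n$, and of no earlier sublinear upper bound for either $g$ or $g_\perp$.

\subsubsection{Main results}

Let $\log^* x$ be the number of times that $\log_2$ must be applied to $x$ to reach a number which is at most $1$.

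\begin{thm}\label{thm:main}
As $n\to\infty$,
\[
\Big(\frac1{12}-o(1)\Big)\frac{n}{\log^* n}\;\le\; g_\perp(n)\;\le\; g(n)\;\le\;\big(2+o(1)\big)\frac{n}{\log^* n}.
\]
In particular, the Pach--Tardos conjecture is false, both for axis-parallel cuts and for cuts in arbitrary directions.
\end{thm}

The theorem also determines the approximation ratio of the dynamic program of \cite{Abed}. For a family $\cF$ of possibly overlapping boxes, let $\alpha(\cF)$ be the largest size of a packing contained in $\cF$. Applying the lower bound to such a packing, and noting that $\alpha(\cF)=|\cF|$ for packings, we get the following.

\begin{cor}\label{cor:misr}
The maximum of $\alpha(\cF)/\sep_\perp(\cF)$ over all families $\cF$ of $n$ boxes is $\Theta(\log^* n)$. The same holds for $\alpha(\cF)/\sep(\cF)$.
\end{cor}

So the bent cuts of \cite{Mitchell,Galvez} cannot be replaced by straight ones without losing the constant factor.

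\subsection{Open questions and potential extensions}\label{sec:open}

We do not know whether $g(n)\log^* n/n$ and $g_\perp(n)\log^* n/n$ converge, and we have not tried to optimize the constant $1/12$. Theorem~\ref{thm:main} gives packings which cannot be partitioned into fewer than $(1/2-o(1))\log^* n$ separable subfamilies. It would be interesting to know whether $O(\log^* n)$ subfamilies always suffice. This would extend the lower bound to weighted packings. Our proof abandons a small proportion of the boxes at each scale and does not give such a partition.

\subsection{Proof techniques}\label{sec:tech}

\subsubsection{Strategy for the lower bound}

Disjoint boxes which meet a common horizontal or vertical line are separable. We call such a family a \emph{stack}. The boxes crossed by one axis-parallel cut form a stack, so a cut which destroys many boxes also exhibits a large separable family.

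We build a cutting sequence which splits a packing of $n$ boxes into groups of size at most $(\log_2 n)^{15}$. Apart from $O(n/\log n)$ exceptions, the boxes lost in this process belong to twelve separable families. Hence the worst ratio $\phi(n)$ between the size of a packing and the size of its largest separable subfamily is at most about $12+\phi((\log_2 n)^{15})$. Iterating this inequality gives the iterated logarithm.

The groups are found by random sampling and planar separators, a combination that we take from the approximation schemes of Adamaszek, Har-Peled and Wiese \cite{AHW}. We also use two classical binary space partitions, recalled in Section~\ref{sec:bsp}. The new step is to organize the lost boxes into a bounded number of separable families.

\subsubsection{Strategy for the upper bound}

The starting point is the upper bound of Borga, Da Silva and Gwynne \cite[Sections 1.4.2 and 5]{BDG} for increasing subsequences in the Brownian separable permutons. They encode an arbitrary increasing subsequence as a \emph{discarding rule} on a fragmentation: at certain branchings, one of the two fragments must be given up. The rule may depend on the entire fragmentation. Even so, a uniformly tagged point survives each balanced branching of this kind with probability bounded away from one, and these factors multiply.

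We design a packing on which every cutting sequence acts as such a rule (Figure~\ref{fig:stair}). It has $m$ generations of nearly equal size. The first is a staircase of planks, and the later ones lie in pairs of thin slots at its two ends. Tagging is used twice.
\begin{enumerate}[(a)]
\item A cutting sequence induces a fragmentation of the planks that it saves. In any wide range of scales, the fragment of a typical tagged plank is split at a distance from that plank which lies in this range. The corresponding cut runs through the left slot or the right slot. We stretch the contents of the slots exponentially, so that each of their rows covers a wide range of scales. Then each row must be discarded in at least one of the two slots (Proposition~\ref{prop:discard}).
\item Now follow a tagged row through the generations. Whenever planks are saved at its position, it survives to the next generation with probability at most about $1/2$. So the boxes saved in all $m$ generations amount to at most about $1+\frac12+\frac14+\dots=2$ generations. Proposition~\ref{prop:upper} proves this by induction.
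\end{enumerate}
Each stretching costs one exponential, so that $m=\log^* n-O(1)$. Placing copies of a configuration in thin empty corridors is reminiscent of Burling's graphs and their geometric realizations \cite{Pawlik}. No result of \cite{BDG} or \cite{Pawlik} is needed in the proofs.

\section{Preliminary results}

We record some basic facts in Section~\ref{sec:basic} and the classical tools for the lower bound in Section~\ref{sec:bsp}.

\subsection{Separable families}\label{sec:basic}

Separability passes to subfamilies and is preserved by the maps $(x,y)\mapsto(ax+b,y)$ with $a\neq0$. The cells present at any given time are convex and pairwise disjoint. Therefore, if a cutting sequence separates $\cS$, then
\begin{equation}\label{eq:meets}
\text{every cell, at every time, contains each member of $\cS$ that it meets.}
\end{equation}

\begin{remark}\label{rem:compact}
Theorem~\ref{thm:main} also holds for disjoint compact rectangles, whether or not the cuts may touch the saved ones. For the lower bound, enlarge the rectangles slightly to disjoint boxes.

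For the upper bound, say that a line \emph{splits} a family if it misses all members and has members on both sides. By induction on its size, a packing is separable if and only if each subfamily with at least two members is split by some line. If arbitrarily small shrinkings of a family of boxes can be split, then a subsequential limit of the lines splits the family itself. So a small enough shrinking of a packing makes the closures disjoint and creates no new separable subfamily.
\end{remark}

\subsection{Binary space partitions and planar separators}\label{sec:bsp}

The first lemma is the usual segment tree construction (see \cite[Chapter 10]{dB}).

\begin{lem}\label{lem:slice}
For every packing of $k\geq1$ boxes there is an axis-parallel cutting sequence such that each final cell meets at most one box, no vertical cut crosses a box, and each box is crossed by at most $2\lceil\log_2(2k)\rceil$ horizontal cuts.
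\end{lem}

\begin{proof}
Let $z_0<\dots<z_s$, with $s<2k$, be the heights of the horizontal sides of the boxes. First cut out the bounding box of the packing. Then treat each cell $X\times(z_a,z_b)$ as follows. For each box which meets the cell and whose vertical range contains $(z_a,z_b)$, cut along its vertical sides. By disjointness these cuts cross no box. The resulting cells which lie inside a box are final. If $b=a+1$, the other resulting cells meet no box and are also final. If $b>a+1$, cut each of them at height $z_{\lfloor (a+b)/2\rfloor}$ and continue with the two halves.

A box can be crossed at this last stage only if the height of one of its horizontal sides lies in $(z_a,z_b)$. At each of the at most $\lceil\log_2 s\rceil$ depths where such cuts occur, there are at most two such intervals. The box meets at most one cell for each interval, since it is never crossed vertically.
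\end{proof}

The second lemma goes back to d'Amore and Franciosa \cite{dAF}; see also Paterson and Yao \cite{PY}. We include a proof of the form that we use.

\begin{lem}\label{lem:four}
For every packing there is an axis-parallel cutting sequence such that each final cell meets at most one box, and each box is crossed by at most two horizontal and at most two vertical cuts.
\end{lem}

\begin{proof}
Cut out the bounding box. Call a side of a cell \emph{clean} if it meets no box. We maintain that every cell meeting at least two boxes has a clean side, and we obey the following rule.
\begin{quote}
A horizontal cut of a cell crosses no box that meets the top or bottom side of that cell. A vertical cut crosses no box that meets its left or right side.
\end{quote}
Let $Q$ be a cell meeting at least two boxes. By symmetry, assume that its top side is clean.

Suppose first that some box meets the bottom side. Among these boxes, let $B$ be one which reaches highest. It does not extend above $Q$. Cut $Q$ at the height of the top of $B$, unless this is the top of $Q$. This obeys the rule, and the upper part has a clean top side. The box $B$ spans the lower part from bottom to top. Cut this part along those vertical sides of $B$ which pass through it. These cuts lie in the boundary of $B$, so they are clean sides of the new cells. At least one cut has been made, since $Q\not\subset B$.

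Suppose next that the bottom side is also clean. If some box has a horizontal side passing through $Q$, cut $Q$ at that height. This obeys the rule, and each part keeps a clean side. Otherwise all boxes meeting $Q$ span it from bottom to top, and vertical cuts which cross nothing isolate them.

The process ends, because all cuts lie on finitely many lines. Once a box has been crossed horizontally, the rule ensures that it meets the top or bottom side of every descendant cell that it meets. So neither of its two pieces is crossed horizontally again. The same is true for vertical cuts. Thus, after the first cut crossing a box, each of its two pieces is crossed at most once, in the other direction.
\end{proof}

Finally, we need the planar separator theorem in the following form.

\begin{thm}[{Lipton and Tarjan \cite[Theorem 2]{LT}}]\label{thm:LT}
There is a constant $C$ such that, for every $t\ge1$, every planar graph with $v$ vertices has a set of at most $Cv/\sqrt t$ vertices whose removal leaves only components with at most $t$ vertices.
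\end{thm}

\section{Estimates for the lower bound}

In this section we show that most members of a packing either fall into small groups enclosed in disjoint boxes, or belong to a bounded number of nearly separable families.

\subsection{Stack systems}

A \textbf{stack system of order $k$} is a packing of the form $\cS_1\cup\dots\cup\cS_k$ with two properties:
\begin{itemize}
\item there are disjoint boxes $B_1,\dots,B_k$ such that the members of $\cS_i$ are contained in $B_i$;
\item there are lines $\ell_1,\dots,\ell_k$, either all vertical or all horizontal, such that every member of $\cS_i$ meets $\ell_i$.
\end{itemize}

\begin{lem}\label{lem:stack}
A stack system $\cS$ of order $k\geq1$ satisfies $|\cS|\le\sep_\perp(\cS)+2k\lceil\log_2(2k)\rceil$.
\end{lem}

\begin{proof}
By symmetry, assume that the lines are vertical. The members of $\cS_i$ then have disjoint vertical ranges, so a horizontal cut crosses at most one of them. Apply Lemma~\ref{lem:slice} to $B_1,\dots,B_k$. At most $2k\lceil\log_2(2k)\rceil$ members of $\cS$ are crossed. The uncrossed members in a given final cell belong to a single $\cS_i$, and further horizontal cuts separate them.
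\end{proof}

\subsection{Grouping the members of a packing}

\begin{prop}\label{prop:group}
Let $n$ be large enough, let $L=\log_2n$, and let $\cF$ be a packing of $n$ boxes. There exist
\begin{itemize}
\item a packing $\cB$ of at most $n/L^2$ boxes, each containing at most $L^{15}$ members of $\cF$, and
\item eight stack systems contained in $\cF$, each of order at most $n/L^2$,
\end{itemize}
such that all but at most $n/L$ members of $\cF$ lie in a box of $\cB$ or belong to one of the stack systems.
\end{prop}

\begin{proof}
The proof has four steps. All implicit constants are absolute.

\medskip
\noindent\emph{\underline{Step 1}: A tiling in which each tile meets few members.}
\medskip

Select each member of $\cF$ independently with probability $L^{-8}$. By Markov's inequality, at most $2n/L^8$ members are selected with probability at least $1/2$. There are at most $4n^4$ boxes whose sides lie on lines extending sides of members. If such a box meets more than $5L^9$ members, it misses all selected members with probability at most $\mathrm e^{-5L}\le n^{-5}$. We can therefore fix a selection of at most $2n/L^8$ members for which each of these boxes either meets a selected member or meets at most $5L^9$ members.

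Within the bounding box of $\cF$, extend the vertical sides of each selected member upwards and downwards, stopping just before they would enter a selected member or leave the bounding box. This is the standard vertical decomposition. It divides the bounding box into $O(n/L^8)$ boxes, which we call \emph{tiles}. Each tile either is a selected member or meets none. In both cases it meets at most $5L^9$ members of $\cF$.

\medskip
\noindent\emph{\underline{Step 2}: Regions and their grids.}
\medskip

Join two tiles if they share a boundary segment of positive length. This graph is planar. By Theorem~\ref{thm:LT} with $t=L^5$, we can remove $O(n/L^{21/2})$ tiles so that each remaining component has at most $L^5$ tiles. Set aside the $O(n/L^{3/2})$ members which meet a removed tile.

The \emph{region} of a component is the interior of the union of the closures of its tiles. Distinct regions are disjoint. The tiles met by a given member form a connected subgraph, so each remaining member is contained in one region.

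For a region with $\tau$ tiles, extend the sides of these tiles to full lines. This gives the \emph{grid} of the region, with at most $2\tau$ lines in each direction. We call the faces of this grid which lie in the region its \emph{squares}. Since $\sum\tau^2\le L^5\sum\tau=O(n/L^3)$, the grids of all regions together have $O(n/L^3)$ vertices, edges and faces.

A member which meets both a horizontal and a vertical line of the grid of its region contains a vertex of that grid. By disjointness there are $O(n/L^3)$ such members, and we set them aside too. For large $n$, at most $n/L$ members have now been set aside. Every other member is of one of three types. It is \emph{small} if it lies in a square. It is \emph{tall} if it meets a horizontal line of its grid and no vertical one, and \emph{wide} in the opposite case.

\medskip
\noindent\emph{\underline{Step 3}: Clusters and the packing $\cB$.}
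\medskip

Fix a region and a column of its grid, and number the horizontal grid lines from bottom to top. Join two tall members of the region in this column if they meet a common grid line. Call the connected components \emph{clusters}. The indices of the lines met by a cluster form an integer interval $[e,f]$, and different clusters in the column have disjoint intervals.

The \emph{core} of the cluster is the part of the column strictly between lines $e$ and $f$. It is empty if $e=f$. For $e\le i<f$, connectedness gives a member of the cluster which meets both line $i$ and line $i+1$. So each square of the core is traversed from bottom to top by a tall member.

Define clusters of wide members, and their cores, in the same way with rows in place of columns. Each square of such a core is traversed from left to right by a wide member. No square is traversed in both ways, because $\cF$ is a packing. Hence all cores are pairwise disjoint.

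Let $\cB$ consist of the non-empty cores and of the squares which lie in no core, over all regions. This is a packing of $O(n/L^3)$ boxes. Each of them lies in a region, so it contains at most $L^5\cdot5L^9\le L^{15}$ members. Every small member lies in a box of $\cB$.

\medskip
\noindent\emph{\underline{Step 4}: The eight stack systems.}
\medskip

Consider a cluster of tall members with interval $[e,f]$. Each of its members lies in the core, or meets line $e$, or meets line $f$. The \emph{hull} of the cluster is the part of the column strictly between lines $e-1$ and $f+1$. It contains the whole cluster. It lies in the region, because each of its grid faces is met by a member of the cluster.

Number the clusters of each column from bottom to top. Their intervals satisfy $f_i<e_{i+1}\le f_{i+1}<e_{i+2}$, so $f_i+1\le e_{i+2}-1$. Thus the hulls of the odd-numbered clusters, over all columns and all regions, are pairwise disjoint, and so are those of the even-numbered ones. Choosing a parity, and then either the first or the last line of each cluster, gives four stack systems of order $O(n/L^3)$. They contain every tall member which is not in the core of its cluster. The wide members give four more.
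\end{proof}

\section{Lower bound for arbitrary packings}

We now deduce the first inequality of Theorem~\ref{thm:main}. For real $x\ge1$, let
\[
\phi(x):=\max\Big\{\frac{|\cF|}{\sep_\perp(\cF)}\;:\;\cF\text{ is a packing with }1\le|\cF|\le x\Big\}.
\]
This function is non-decreasing, with $\phi(x)\le x$ and $g_\perp(n)\ge n/\phi(n)$. It is therefore enough to prove the following.

\begin{prop}\label{prop:lower}
We have $\phi(n)\le(12+o(1))\log^*n$ as $n\to\infty$.
\end{prop}

\begin{proof}
Let $\cF$ be a packing of $n$ boxes with $n$ large. Put $L=\log_2n$ and $\sigma=\sep_\perp(\cF)$. Take $\cB$ and the eight stack systems from Proposition~\ref{prop:group}, and apply Lemma~\ref{lem:four} to $\cB$.

Consider the members of $\cF$ which lie in a box of $\cB$. In each box, the crossed members meet one of at most two horizontal and two vertical lines. So the crossed members are covered by four more stack systems of order at most $n/L^2$. By Lemma~\ref{lem:stack}, each of the twelve stack systems has at most $\sigma+2n/L$ members.

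The uncrossed members are distributed among the final cells, with at most $L^{15}$ in each. Continuing optimally inside each final cell separates a fraction at least $1/\phi(L^{15})$ of them. Their number is thus at most $\phi(L^{15})\,\sigma$. Adding up,
\begin{equation}\label{eq:rec}
n\le\frac nL+12\Big(\sigma+\frac{2n}{L}\Big)+\phi(L^{15})\,\sigma,
\qquad\text{that is,}\qquad
\frac n\sigma\le\frac{12+\phi(L^{15})}{1-25/L}.
\end{equation}

Fix $\eps>0$. Let $n_0$ be large and define $n_{k+1}=2^{n_k^{1/15}}$. The numbers $c_k=n_k^{1/30}$ satisfy $c_{k+1}=2^{c_k^2/30}\ge2^{c_k}$ as soon as $c_0\ge30$. Hence $\log^*n_k\ge k$, and by taking $n_0$ large we also get
\[
\prod_{k\ge0}\Big(1-\frac{25}{\log_2n_k}\Big)^{-1}\le1+\eps .
\]
If $n_k<n\le n_{k+1}$, then $L^{15}\le n_k$. So \eqref{eq:rec} gives
\[
\phi(n_{k+1})\le\frac{12+\phi(n_k)}{1-25/\log_2n_k},
\]
and by induction $\phi(n_k)\le(1+\eps)(12k+n_0)$. For $n_k<n\le n_{k+1}$ we conclude that $\phi(n)\le(1+\eps)(12\log^*n+12+n_0)$. As $\eps$ is arbitrary, the proposition follows.
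\end{proof}

\section{Estimates for the upper bound}

In this section we construct the packings of Figure~\ref{fig:stair} and prove two estimates for their separable subfamilies (Propositions~\ref{prop:local} and~\ref{prop:discard}). From now on cuts may have any direction. We write $[N]=\{1,\dots,N\}$.

\subsection{Nested staircases}\label{sec:constr}

Fix an even integer $N_1\ge128$. For $m\ge2$, given $N_{m-1}$, set
\begin{equation}\label{eq:param}
M:=N_{m-1},\qquad K:=M^4,\qquad d_j:=K^{2j+2}\quad(0\le j\le M),\qquad N=N_m:=K^{2M+3}.
\end{equation}
Thus $d_M=N/K$, and both $N$ and $d_M$ are multiples of $2M$. We also put
\[
\eps_m:=\sum_{i=1}^{m-1}\frac1{N_i}\le\frac2{N_1}.
\]

Let $\mathbf y=(y_0,\dots,y_{N_m})$ be a strictly monotone real sequence, increasing or decreasing. Its \textbf{row} $i\in[N_m]$ is the open interval $Y_i$ between $y_{i-1}$ and $y_i$. A box \textbf{occupies} row $i$ if its vertical range contains $Y_i$.

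For every such $\mathbf y$ and every bounded open interval $X$, we define a packing $\cF_m(\mathbf y,X)$. Each member will have horizontal range contained in $X$, and vertical range bounded by two terms of $\mathbf y$. It suffices to treat $X=(-1,2)$. The other cases are obtained by an increasing affine change of the first coordinate.

For $m=1$, take the boxes $X\times Y_i$ with $i\in[N_1]$.

For $m\ge2$, let $h$ be the smallest length of a row, let $H=|y_N-y_0|$, and put $\lambda=h/(4H)\le1/4$. Define the \textbf{planks}
\[
W_i:=(l_i,r_i)\times Y_i,\qquad l_i:=-\lambda^{i},\qquad r_i:=1+\lambda^{N+1-i},\qquad i\in[N].
\]
Both $l_i$ and $r_i$ increase with $i$, and every interval $(l_i,r_i)$ contains $[0,1]$. A \textbf{site} is an odd multiple $u$ of $M$ with $d_M<u<N-d_M$. Its \textbf{block} is
\[
B_u:=\{u-M+1,\dots,u+M\}.
\]
The blocks are disjoint subsets of $[N]$. To each site we attach a \textbf{left copy} and a \textbf{right copy},
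\[
\cF_u^+:=\cF_{m-1}\big((y_{u+d_j})_{j=0}^{M},\,(l_u,l_{u+1})\big),\qquad
\cF_u^-:=\cF_{m-1}\big((y_{u-d_j})_{j=0}^{M},\,(r_u,r_{u+1})\big).
\]
The family $\cF_m(\mathbf y,X)$ consists of the planks and the members of all these copies.

This is a packing. Different copies have disjoint horizontal ranges. The copy $\cF_u^+$ avoids $W_i$ horizontally if $i>u$, and vertically if $i\le u$. The copy $\cF_u^-$ avoids $W_i$ horizontally if $i\le u$, and vertically if $i>u$.

A box which occupies row $j\in[M]$ of the copy $\cF_u^\pm$ occupies all the rows of $\mathbf y$ with index in $I_{u,j}^\pm$, where
\begin{equation}\label{eq:I}
I^+_{u,j}:=\{u+d_{j-1}+1,\dots,u+d_j\},\qquad I^-_{u,j}:=\{u-d_j+1,\dots,u-d_{j-1}\}.
\end{equation}
The size of $\cF_m(\mathbf y,X)$ does not depend on $\mathbf y$ or $X$. We denote it by $f_m$.

\begin{lem}\label{lem:size}
For all $m\ge1$ we have $(m-\eps_m)N_m\le f_m\le mN_m$. Moreover $\log^*f_m\le m+O(1)$, with a constant depending only on $N_1$.
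\end{lem}

\begin{proof}
There are exactly $(1-2/K)N/M$ copies. So $\rho_m=f_m/N_m$ satisfies $\rho_1=1$ and $\rho_m=1+(1-2/K)\rho_{m-1}$. This gives $\rho_m\le m$. Since $m-1\le M$, it also gives $\rho_m\ge1+\rho_{m-1}-1/M$, and hence $\rho_m\ge m-\eps_m$.

As $M\ge128$, we have $\log_2N=(8M+12)\log_2M\le M^2$. So $b_m=4N_m^2$ satisfies $\log_2b_m\le b_{m-1}$. The last claim follows because $f_m\le b_m$.
\end{proof}

The rapid convergence of the ends of the planks prevents slanted cuts from detaching the copies. The next lemma makes this precise.

\begin{lem}\label{lem:lock}
Let $m\geq 2$, and fix a cutting sequence which separates $\cS\subset\cF_m(\mathbf y,(-1,2))$. Suppose that $\cS$ contains planks $W_a,W_i,W_{i'}$, and a box $T$ which occupies rows $i$ and $i'$. Suppose also that, for some site $u$,
\[
\text{either}\quad T\in\cF_u^+\text{ and }a<u,\qquad\text{or}\quad T\in\cF_u^-\text{ and }a>u+1 .
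\]
Then every cell which contains $W_a$ and $W_i$ also contains $W_{i'}$.
\end{lem}

\begin{proof}
The proof uses only the planks and the slot containing $T$. Reflecting by $x\mapsto1-x$ and reversing $\mathbf y$ exchanges the two cases, so we treat the first one. Let $Q$ be a cell containing $W_a$ and $W_i$. Write $c_k$ for the midpoint of $Y_k$. Pick $x$ in the horizontal range of $T$, so that $-\lambda^u<x<0$.

By convexity, $Q$ contains the segment from $(0,c_i)\in W_i$ to $(-\lambda^a/2,c_a)\in W_a$. This segment reaches abscissa $x$ after a fraction $2|x|/\lambda^a<2\lambda$ of its length. Its height there differs from $c_i$ by less than $2\lambda H=h/2$, and so lies in $Y_i$. Thus $Q$ meets $T$, and $T\subset Q$ by \eqref{eq:meets}.

Consequently $Q$ contains the segment from $(x,c_{i'})\in T$ to $(1,c_i)\in W_i$. This segment reaches abscissa $0$ after a fraction less than $\lambda$ of its length, at a height which is still in $Y_{i'}$. Thus $Q$ meets $W_{i'}$, and \eqref{eq:meets} applies again.
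\end{proof}

\subsection{Two estimates on the occupied rows}\label{sec:two}

For $\cS\subset\cF_m(\mathbf y,X)$, let $J(\cS)\subset[N_m]$ be the set of rows occupied by at least one member of $\cS$. In this subsection we fix $m\ge2$ and a separable family $\cS\subset\cF_m(\mathbf y,(-1,2))$. We write
\[
J:=J(\cS),\qquad A:=\{i\in[N]:W_i\in\cS\}\subset J,\qquad J_u^\pm:=J(\cS\cap\cF_u^\pm)\subset[M],
\]
where $J_u^\pm$ refers to the rows of the copy $\cF_u^\pm$.

The first estimate says that a site whose copies are used almost always has its whole block occupied.

\begin{prop}\label{prop:local}
At most $8MN/K^2$ sites $u$ satisfy both $B_u\not\subset J$ and $J_u^+\cup J_u^-\neq\emptyset$.
\end{prop}

\begin{proof}
Fix $j\in[M]$, and suppose that $j\in J_u^+$ and $B_u\not\subset J$. Then $I_{u,j}^+$ lies in a maximal run of consecutive elements of $J$, of length at least $d_j-d_{j-1}\ge d_j/2$. This run does not contain $B_u$, so its first element $p$ satisfies $u-M+1<p\le u+d_{j-1}+1$. There are at most $2N/d_j$ runs of this length, and each of them arises from at most $d_{j-1}+M\le2d_{j-1}$ values of $u$. So there are at most $4N/K^2$ such sites.

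The case $j\in J_u^-$ is the same, using the last element of the run. Summing over $j$ and the two signs gives the claim.
\end{proof}

The second estimate provides the discarding rule. At almost every site where a plank is saved, each row is given up in at least one of the two copies.

\begin{prop}\label{prop:discard}
At most $20MN/K$ sites $u$ satisfy both $B_u\cap A\neq\emptyset$ and $J_u^+\cap J_u^-\neq\emptyset$.
\end{prop}

\begin{proof}
Fix $j\in[M]$. It suffices to show that at most $20N/K$ sites satisfy $B_u\cap A\neq\emptyset$ and $j\in J_u^+\cap J_u^-$. Put $d=d_{j-1}$ and $q=Kd$. Then $M\le d$, $d_j=Kq$ and $q\le N/K^2$.

\medskip
\noindent\emph{\underline{Step 1}: The fragmentation of the saved planks.}
\medskip

Fix a cutting sequence which separates $\cS$, and write $A=\{a_1<\dots<a_s\}$. All planks meet the line $x=1/2$. By convexity and \eqref{eq:meets}, the set of $k$ for which $W_{a_k}$ lies in a given cell is an interval of $[s]$. The cutting sequence therefore induces a fragmentation of $[s]$ into intervals.

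For $1\le e<s$, let $t_e$ be the step at which $W_{a_e}$ and $W_{a_{e+1}}$ are put in different cells. Each step splits at most one interval, into two intervals, so the times $t_e$ are distinct.

\medskip
\noindent\emph{\underline{Step 2}: The fragment of a tagged plank is typically split at an intermediate distance.}
\medskip

Call $k\in[s]$ \emph{typical} if the following hold:
\begin{enumerate}[(i)]
\item $q<k\le s-q$;
\item $a_{k+q}-a_{k-q}\le d_j/2$;
\item the index $e$ minimizing $t_e$ over $k-q\le e<k+q$ satisfies $|e-k|>2d$.
\end{enumerate}
At most $2q\le N/K$ indices violate (i). The sum of $a_{k+q}-a_{k-q}$ over the indices satisfying (i) is at most $2qN$. So at most $4qN/d_j=4N/K$ of them violate (ii).

Suppose that $k$ satisfies (i) and violates (iii). Then its minimizer $e$ satisfies $t_e\le t_{e'}$ whenever $|e'-e|\le q/2$. Two distinct indices with this property are more than $q/2$ apart, so there are at most $2N/q+1\le3N/q$ of them. Each is within distance $2d$ of at most $5d$ values of $k$. This accounts for at most $15N/K$ indices. In total, at most $20N/K$ indices are not typical.

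\medskip
\noindent\emph{\underline{Step 3}: A typical tagged plank forces a row to be discarded.}
\medskip

Let $u$ be a site with $j\in J_u^+\cap J_u^-$, and let $a_k\in B_u$. We claim that $k$ is not typical. Since the blocks are disjoint, this and Step 2 complete the proof.

Suppose that $k$ is typical, and let $e$ be as in (iii). Just after step $t_e$, the planks with indices $a_{k-q},\dots,a_e$ lie in one cell, and those with indices $a_{e+1},\dots,a_{k+q}$ lie in another.

If $e>k+2d$, then
\[
a_{k-q}\le a_k-q<u,\qquad a_e>a_k+2d>u+d,\qquad a_{e+1}\le a_k+d_j/2\le u+d_j .
\]
So $a_e$ and $a_{e+1}$ belong to $I_{u,j}^+$. As $j\in J_u^+$, some $T\in\cS\cap\cF_u^+$ occupies both of these rows. This contradicts Lemma~\ref{lem:lock} with $(a,i,i')=(a_{k-q},a_e,a_{e+1})$.

If $e<k-2d$, then
\[
a_{k+q}\ge a_k+q>u+1,\qquad a_{e+1}\le a_k-2d\le u-d,\qquad a_e\ge a_k-d_j/2>u-d_j .
\]
So $a_e$ and $a_{e+1}$ belong to $I_{u,j}^-$, and some $T\in\cS\cap\cF_u^-$ occupies both rows. This contradicts Lemma~\ref{lem:lock} with $(a,i,i')=(a_{k+q},a_{e+1},a_e)$.
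\end{proof}

\section{Upper bound for nested staircases}

It remains to prove the last inequality of Theorem~\ref{thm:main}. We first show that a separable subfamily has at most about two members per occupied row, however many generations there are.

\begin{prop}\label{prop:upper}
For all $m\ge1$, all $\mathbf y$ and $X$, and every separable $\cS\subset\cF_m(\mathbf y,X)$,
\[
|\cS|\le2\,|J(\cS)|+\eps_mN_m .
\]
\end{prop}

\begin{proof}
We use induction on $m$. For $m=1$ we have $|\cS|=|J(\cS)|$. Let $m\ge2$. By affine invariance we may assume that $X=(-1,2)$, and we use the notation of Section~\ref{sec:two}.

Call a site \emph{exceptional} if it is counted in Proposition~\ref{prop:local} or in Proposition~\ref{prop:discard}. There are at most $21MN/K$ exceptional sites. We claim that every other site satisfies
\begin{equation}\label{eq:block}
|J_u^+|+|J_u^-|\le|J\cap B_u|-\tfrac12|A\cap B_u| .
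\end{equation}
The right side is non-negative because $A\subset J$. There are three cases.
\begin{itemize}
\item If $B_u\not\subset J$, the left side is $0$.
\item If $B_u\subset J$ and $A\cap B_u=\emptyset$, the right side equals $2M$, which bounds the left side.
\item If $B_u\subset J$ and $A\cap B_u\neq\emptyset$, then $J_u^+$ and $J_u^-$ are disjoint subsets of $[M]$. The left side is at most $M$, and the right side is at least $M$.
\end{itemize}
This proves \eqref{eq:block}. At an exceptional site, the left side is at most $2M$. Summing over all sites, and using again that $A\subset J$, we obtain
\begin{equation}\label{eq:sum}
\sum_u\big(|J_u^+|+|J_u^-|\big)\le|J|-\frac{|A|}2+\frac{42M^2N}{K}.
\end{equation}

Each family $\cS\cap\cF_u^\pm$ is separable, so it has at most $2|J_u^\pm|+\eps_{m-1}M$ members by the induction hypothesis. There are at most $N/M$ copies. Together with \eqref{eq:sum}, this gives
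\[
|\cS|\le|A|+2\Big(|J|-\frac{|A|}2+\frac{42M^2N}{K}\Big)+\eps_{m-1}N
=2|J|+\Big(\eps_{m-1}+\frac{84}{M^2}\Big)N .
\]
Since $M\ge128$, the last bracket is at most $\eps_{m-1}+1/M=\eps_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound follows from Proposition~\ref{prop:lower}. For the upper bound, fix an even $N_1\ge128$ and put $\eps=2/N_1$. By Proposition~\ref{prop:upper} and Lemma~\ref{lem:size}, each packing $\cF_m=\cF_m(\mathbf y,X)$ satisfies
\[
\frac{\sep(\cF_m)}{f_m}\le\frac{2+\eps}{m-\eps}.
\]
For large $n$, let $m$ be the largest integer with $f_m\le\sqrt n$. Then $f_{m+1}>\sqrt n$, so $m\ge\log^*n-O(1)$ by Lemma~\ref{lem:size}. Place $\lceil n/f_m\rceil$ translates of $\cF_m$ side by side, and keep any $n$ of their members. A separable subfamily of this packing meets each translate in a separable family. Therefore
\[
g(n)\le(n+\sqrt n)\,\frac{2+\eps}{m-\eps}\le\big(2+\eps+o(1)\big)\frac n{\log^*n}.
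\]
Since $N_1$ can be taken arbitrarily large, the theorem follows.
\end{proof}

\end{document}
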